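\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{a4wide,enumitem,parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{question}{Question}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
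\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}

\title{Isometry groups of manifolds commensurable to\\ a locally symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a symmetric space of non-compact type and $\Gamma$ a torsion-free lattice in its isometry group. The manifold $\Gamma\backslash X$ is called asymmetric if the identity is its only isometry. Closed asymmetric real hyperbolic manifolds exist in every dimension, but their construction relies on non-arithmetic lattices and does not extend to higher rank. We show that, for every $X$, every commensurability class of lattices yields infinitely many asymmetric manifolds. If the lattices in the class are irreducible and large, then every finite group is the full isometry group of a manifold in the class. The asymmetric manifolds come from congruence subgroups, defined by putting weights on a basis of a $p$-adic Lie algebra.
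\end{abstract}

\section{Introduction}

Let $X$ be a symmetric space of non-compact type and $\Gamma\subset\Isom(X)$ a torsion-free lattice. The isometry group of the manifold $\Gamma\backslash X$ is the finite group $N_{\Isom(X)}(\Gamma)/\Gamma$. We call the manifold \textit{asymmetric} if this group is trivial. A typical manifold is expected to have little symmetry (see \cite{Pup} on this problem of Raymond and Schultz). For locally symmetric manifolds, already the existence problem is unsettled.

\begin{question}\label{q1}
Does every symmetric space of non-compact type have a closed asymmetric quotient?
\end{question}

The answer is positive for real hyperbolic spaces. Greenberg \cite{Gre} and Kojima \cite{Koj} realized every finite group as an isometry group in dimensions 2 and 3. Long and Reid \cite{LR} found closed hyperbolic manifolds without orientation-preserving symmetries in all dimensions. Belolipetsky and Lubotzky \cite{BL} then realized every finite group as a full isometry group in all dimensions. The last two papers start from a non-arithmetic lattice. Its commensurator is discrete, so all normalizers that occur lie in one fixed lattice. This is never the case for irreducible lattices of higher rank.

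For arithmetic lattices we only know of particular constructions. Kolpakov and Slavich \cite{KS} realize every finite group by non-compact arithmetic hyperbolic 4-manifolds, and some fake projective planes have no automorphisms \cite{CS}. The difficulty is that two requirements compete. Maximal lattices are self-normalizing but tend to have torsion, whereas the usual torsion-free subgroups, the principal congruence subgroups, are normal. To our knowledge, Question \ref{q1} and the following stronger version have remained open. Two lattices are \textit{commensurable} if their intersection has finite index in both.

\begin{question}\label{q2}
Is every lattice in $\Isom(X)$ commensurable to the fundamental group of an asymmetric quotient of $X$?
\end{question}

We answer both questions positively. Throughout, $\h\neq0$ is a real semisimple Lie algebra without compact ideals and $H$ is an open subgroup of $\Aut(\h)$. Examples of such groups are $\Isom(X)$, its orientation-preserving subgroup and, for Hermitian $X$, the group of biholomorphisms of $X$.

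\begin{theorem}\label{thm:main}
Every lattice in $H$ is commensurable to the members of an infinite chain $\Gamma_1\supsetneq\Gamma_2\supsetneq\cdots$ of torsion-free lattices with $N_H(\Gamma_m)=\Gamma_m$ for all $m$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $X$ be a symmetric space of non-compact type.
\begin{enumerate}[label=(\roman*)]
\item Every commensurability class of finite-volume quotients of $X$ contains infinitely many asymmetric manifolds. In particular, $X$ has closed asymmetric quotients.
\item If $X$ is Hermitian, every commensurability class of lattices of biholomorphisms contains a torsion-free $\Gamma$ such that $\Gamma\backslash X$ has no non-trivial holomorphic automorphism.
\item If the hyperbolic plane is not a factor of $X$, there is a closed manifold $\Gamma\backslash X$, locally symmetric for the Killing metric, with $\Out(\Gamma)=1$ and without non-trivial homeomorphisms of finite order.
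\end{enumerate}
\end{corollary}

We do not claim that the manifolds in (i) and (iii) are orientable. Nor can they always be chosen to cover a given manifold, see Example \ref{ex:covers}.

A group is \textit{large} if a subgroup of finite index maps onto a non-abelian free group. For large lattices the isometry group can be prescribed.

\begin{theorem}\label{thm:large}
Let $\Lambda\subset H$ be an irreducible large lattice and $\Phi$ a finite group. There are torsion-free lattices $\Theta$ commensurable to $\Lambda$, of arbitrarily large covolume, with $N_H(\Theta)/\Theta\cong\Phi$.
\end{theorem}

This applies to all lattices of the hyperbolic plane and of hyperbolic 3-space \cite{Ago,CLR}. It also applies to the arithmetic real hyperbolic lattices defined by quadratic forms \cite{Lub}. So the theorem of Belolipetsky and Lubotzky holds within each of these commensurability classes, and in particular for closed arithmetic manifolds of every dimension $n\geq2$.

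Our method comes from work of Lathouwers and Witdouck \cite{LW} on the $R_\infty$--property. They rescale the edge generators of a nilpotent group attached to a graph by integer weights. This keeps the commensurability class, but automorphisms must now respect the Smith normal form of the weights, which eliminates unwanted symmetries of the graph. We apply the same rescaling to the Lie algebra of a $p$-adic congruence subgroup. Since normalizers grow in $p$-groups, we also have to add a small finite group of order prime to $p$. The resulting groups are defined in section \ref{sec:groups}. In section \ref{sec:weights} we choose the weights and combine six primes so that no torsion survives in the lattice. The two theorems are proved in sections \ref{sec:asym} and \ref{sec:large}.

\section{Preliminaries}

\subsection{Lattices and their commensurators}

We use the following standard facts, see \cite{Rag,Mar}. Lattices in $H$ are finitely generated. By the Borel density theorem, the normalizer of a lattice is a lattice, and a lattice has no non-trivial virtually solvable normal subgroup. By the Kazhdan--Margulis theorem, covolumes are bounded away from zero, so every lattice lies in a maximal one. Consequently
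\begin{equation}\label{eq:max}
N_H(\Lambda')=\Lambda\quad\text{if $\Lambda$ is a maximal lattice and $\Lambda'\lhd\Lambda$ has finite index.}
\end{equation}
From now on, $\Lambda$ is a maximal lattice in $H$ and $\Delta$ is its commensurator in $H$. The group $\Delta$ contains the normalizer of every finite index subgroup of $\Lambda$.

\begin{lemma}\label{lem:linear}
There is a faithful representation $\iota:\Delta\to\GL_N(\Q)$. If $\Lambda$ is irreducible, we can choose $N$ such that for every $g\in\Delta$ the group $g\Lambda g^{-1}$ contains the kernel of a homomorphism $\Lambda\to\GL_N(\Z/r\Z)$ for some $r\geq1$.
\end{lemma}
\begin{proof}
Linearity over $\Q$ passes to finite direct products and, by induction of representations, to overgroups of finite index. The group $\Delta\cap H^0$ is the product of the commensurators of the irreducible factors of $\Lambda\cap H^0$. So we may assume that $\Lambda$ is irreducible.

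Suppose that $\Lambda$ is not arithmetic. By Margulis' theorems \cite[Chapter IX]{Mar}, $H$ has rank one and $\Delta$ is discrete. Thus $\Delta=\Lambda$ and the second claim is trivial. A lattice of the hyperbolic plane is virtually a free group or a surface group, hence linear over $\Q$. In the other cases, rigidity implies that $\Lambda\cap H^0$ is linear over a number field \cite{Rag,GR,MR}, hence over $\Q$.

Suppose that $\Lambda$ is arithmetic. Then $\Delta\cap H^0$ is identified with a subgroup of $\mathbf H(\Q)$ for an adjoint semisimple $\Q$-group $\mathbf H$, in such a way that $\Lambda\cap H^0$ is commensurable to $\mathbf H(\Z)$ \cite{Bor66}. Let $\iota$ be induced from a faithful representation of $\mathbf H$. A finite index subgroup of $\Lambda$ preserves a $\Z$-form of $\Q^N$, so after a change of basis $\iota(\Lambda)\subset\GL_N(\Z)$. The group $\iota^{-1}(\GL_N(\Z))$ is virtually contained in $\mathbf H(\Z)$. It is therefore discrete, and equals $\Lambda$ by maximality. If $q\,\iota(g)$ and $q\,\iota(g)^{-1}$ are integral for an integer $q\geq1$, then $g^{-1}\lambda g\in\Lambda$ for all $\lambda\in\Lambda$ with $\iota(\lambda)\equiv1\bmod q^2$.
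\end{proof}

\begin{lemma}\label{lem:alpha}
There are a semisimple Lie algebra $\g\neq0$ over $\Q$ and a homomorphism $\alpha:\Delta\to\Aut(\g)$ which is injective on $\Lambda$ and maps a finite index subgroup of $\Lambda$ onto a Zariski dense subgroup of $\Aut(\g)^0$.
\end{lemma}
\begin{proof}
Let $\mathbf G$ be the identity component of the Zariski closure of $\iota(\Lambda)$. It depends only on the commensurability class of $\Lambda$, so it is normalized by $\iota(\Delta)$. Let $\g$ be the quotient of the Lie algebra of $\mathbf G$ by its radical, and let $\alpha$ be the action of $\Delta$ on $\g$. The map $\mathbf G\to\Aut(\g)^0$ is surjective with solvable kernel. This gives the density. It also shows that $\Lambda\cap\ker\alpha$ is virtually solvable, hence trivial.
\end{proof}

\subsection{Congruence subgroups}\label{sec:congruence}

Let $\cL$ be the $\Z$-span of a Chevalley basis of a split semisimple Lie algebra. Let $p\geq5$ be a prime for which the Killing form is unimodular on $L=\cL\otimes\Z_p$. We write
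\[
\cA=\Aut(L\otimes\Q_p),\qquad \cA_0=\Aut(L),\qquad \cA_m=\{a\in\cA_0\mid a\equiv1\bmod p^m\}\quad(m\geq1).
\]
Let $\cA^+\subset\cA_0$ be the image of the group of $\Z_p$-points of the simply connected Chevalley group. We write $\cA(p)$, $\cA_m(p)$ and $\cA^+(p)$ when the prime varies.

By unimodularity, $\ad$ identifies $p^mL$ with the derivations of $L$ that vanish modulo $p^m$. Hence $\Exp(x)=\exp(\ad x)$ defines a bijection $\Exp:pL\to\cA_1$. We call its inverse $\Log$. The power series for these maps give the following properties.
\begin{enumerate}[label=(E\arabic*)]
\item For $a,b\in\cA_1$ we have $a\equiv b\bmod p^m$ if and only if $\Log a\equiv\Log b\bmod p^mL$. Moreover, $\Log$ induces a group isomorphism $\cA_m/\cA_{2m}\cong p^mL/p^{2m}L$.
\item If $g\in\cA$ and both $a$ and $gag^{-1}$ lie in $\cA_1$, then $\Log(gag^{-1})=g\Log a$.
\item The group $\cA_1$ is a torsion-free pro-$p$ group. It lies in $\cA^+$, because the exponential of $x\in pL$ also converges in the simply connected group.
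\end{enumerate}

We recall the strong approximation theorem of Weisfeiler and Nori \cite{Wei,Nor}. Let $\widetilde{\mathbf G}$ be a simply connected semisimple $\Q$-group. For every finitely generated Zariski dense subgroup of $\widetilde{\mathbf G}(\Q)$ there is a finite set of primes $S$ such that the subgroup is dense in $\prod_{p\notin S}\widetilde{\mathbf G}(\Z_p)$.

Choose a number field $\E$ over which $\g$ splits, and an isomorphism $\g\otimes\E\cong\cL\otimes\E$. Infinitely many primes $p\equiv1\bmod24$ split completely in $\E$. For each of them we fix an embedding $\E\to\Q_p$. Together with $\alpha$, it gives a homomorphism $\rho_p:\Delta\to\cA(p)$.

\begin{lemma}\label{lem:approx}
If $p_1,\dots,p_t$ are distinct and sufficiently large primes of this kind, then the closure of the image of $\Lambda$ in $\prod_i\cA(p_i)$ lies between $\prod_i\cA^+(p_i)$ and $\prod_i\cA_0(p_i)$.
\end{lemma}
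\begin{proof}
The upper bound holds because $\Lambda$ is finitely generated. Let $\widetilde{\mathbf G}$ be the simply connected cover of $\Aut(\g)^0$. The cokernel of $\widetilde{\mathbf G}(\Q)\to\Aut(\g)^0(\Q)$ is abelian of finite exponent. So a finite index subgroup of $\alpha(\Lambda)$ is the image of a finitely generated Zariski dense subgroup of $\widetilde{\mathbf G}(\Q)$, to which strong approximation applies. Our isomorphism identifies $\widetilde{\mathbf G}$ with the Chevalley group over $\E$, and this identification is integral at all but finitely many primes. The lower bound follows.
\end{proof}

\section{Groups associated to weighted modules}\label{sec:groups}

In this section $\cL$ is simple and $p$ is as in section \ref{sec:congruence}. We attach open subgroups of $\cA_0$ to a choice of weights and determine their normalizers.

\subsection{Definition and structure of the groups $K_m$}

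Let $F\subset\cA_0$ be a non-trivial finite group of order prime to $p$. Averaging over $F$ gives a decomposition $L=L^F\oplus L'$, which is orthogonal for the Killing form. Every element of $N_\cA(F)$ preserves $L'\otimes\Q_p$.

\begin{definition}
A \textit{weighted module} for $F$ is an $F$-invariant module of the form
\[ M=\bigoplus_{b\in B}p^{k(b)}\Z_p\,b, \]
where $B$ is a basis of $L'$ and $k:B\to\{0,1,2\}$ is a weight function. Its \textit{stabilizer} is $C=\{g\in N_\cA(F)\mid gM=M\}$. We call $(F,M)$ \textit{admissible} if $C\subset\cA_0$.
\end{definition}

The numbers $p^{k(b)}$ form the Smith normal form of the inclusion $M\subset L'$. As in \cite[Section 5.2]{LW}, they restrict the automorphisms. Let $W_i\subset L/pL$ be the span of the vectors $b\in B$ with $k(b)\leq i$. This subspace is the image of $L\cap p^{-i}M$. Hence
\begin{equation}\label{eq:flag}
\text{every element of $\cA_0$ that preserves $M$ also preserves $W_0$ and $W_1$.}
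\end{equation}

For an admissible pair $(F,M)$ and $m\geq2$ we put
\[
P=C\cap\cA_1,\qquad U_m=\Exp(p^mM+p^{2m}L),\qquad K_m=U_mPF.
\]
By (E1) and (E2), $U_m$ is an open subgroup of $\cA_m$ normalized by $C$. Both $P$ and $F$ are normal in $C$. They intersect trivially by (E3), so they commute. Thus $K_m$ is an open subgroup of $\cA_0$ normalized by $C$. It is the semidirect product of the torsion-free pro-$p$ group $U_mP=K_m\cap\cA_1$ with $F$. The next lemma recovers the weighted module from this group.

\begin{lemma}\label{lem:recover}
We have $\Log(U_mP)\cap L'=p^mM$. In particular, $K_{m+1}\subsetneq K_m$.
\end{lemma}
\begin{proof}
The inclusion $\supset$ is clear. Conversely, let $x\in pL'$ and suppose that $\Exp x=uc$ with $u\in U_m$ and $c\in P$. Then $\Exp x\equiv c\bmod p^m$, and $c$ commutes with $F$. By (E1) and (E2) we get $fx\equiv x\bmod p^mL$ for all $f\in F$. The average of the elements $fx$ is zero, so $x\in p^mL$. It follows that $c\in\cA_m$, and therefore
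\[ x\equiv\Log u+\Log c\mod p^{2m}L. \]
Here $\Log c\in L^F$. Projecting to $L'$ gives $x\in p^mM+p^{2m}L'$. This module equals $p^mM$, because $m\geq2$ and $p^2L'\subset M$.
\end{proof}

\subsection{Normalizers of the groups $K_m$}

\begin{proposition}\label{prop:normalizer}
Let $(F,M)$ be admissible and $m,m'\geq2$. Then $N_\cA(K_m)=U_mC$. If $K_m$ and $K_{m'}$ are conjugate in $\cA$, then $m=m'$.
\end{proposition}
\begin{proof}
We already know that $U_mC$ normalizes $K_m$. Let $g\in\cA$ satisfy $gK_mg^{-1}=K_{m'}$. Conjugation by $g$ maps the normal Sylow pro-$p$ subgroup $U_mP$ onto $U_{m'}P$, and it maps $F$ to a complement of $U_{m'}P$. By the Schur--Zassenhaus theorem, these complements are conjugate under $U_{m'}P$. After multiplying $g$ on the left by an element of that group, we may therefore assume that $g\in N_\cA(F)$.

Now (E2) and Lemma \ref{lem:recover} give $g(p^mM)=p^{m'}M$. Since $g$ preserves the non-degenerate Killing form on $L'\otimes\Q_p$, it has determinant $\pm1$ on this space. Hence $m=m'$ and $g\in C$.
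\end{proof}

\section{Choosing the weights}\label{sec:weights}

From here on, all primes are congruent to $1$ modulo $24$ and sufficiently large in terms of $\cL$. We first treat simple $\cL$, with a separate argument for $\mathfrak{sl}_2$.

\subsection{Lie algebras of rank at least two}

\begin{lemma}\label{lem:higher}
Let $\cL$ be simple of rank $r\geq2$ and let $\ell\in\{3,4\}$. There is an admissible pair $(F,M)$ such that $F\subset\cA^+$ is cyclic of order $\ell$ and $C=PF$. In particular, $N_\cA(K_m)=K_m$ for all $m\geq2$.
\end{lemma}
\begin{proof}
Number the simple roots $\alpha_1,\dots,\alpha_r$ so that $\beta=\alpha_1+\alpha_2$ is a root. Write $e_\gamma$ for the root vectors, and put $e_i=e_{\alpha_i}$, $f_i=e_{-\alpha_i}$ and $h_i=[e_i,f_i]$. For a unit $a$, let $t(a)$ be the automorphism that fixes the $h_i$ and multiplies $e_\gamma$ by $a^{\operatorname{ht}\gamma}$.

Let $\zeta\in\Z_p$ have order $\ell$, and put $\sigma=t(\zeta)$ and $F=\langle\sigma\rangle$. The map $a\mapsto t(a^2)$ is induced by the sum of the positive coroots, and $\zeta$ is a square in $\Z_p$. So $F\subset\cA^+$. For $j\in\Z/\ell\Z$ let $L_j$ be the $\zeta^j$-eigenspace of $\sigma$ on $L$, and let $\bar L_j$ be its reduction modulo $p$.

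\textit{The weights.} Define $h=\sum c_ih_i$ by $\alpha_i(h)=i$ for $i=1,\dots,r$. The $c_i$ are positive rational numbers, since the inverse Cartan matrix has positive entries. They are therefore units in $\Z_p$ for large $p$. Put
\[
e=\sum_ie_i\in L_1,\qquad f=\sum_ic_if_i\in L_{-1},\qquad
Y=\begin{cases}\{e_1+e_{-\beta}\}&\text{if }\ell=3,\\ \{e_1,\ e_\beta+e_{-\beta}\}&\text{if }\ell=4.\end{cases}
\]
Then $[e,f]=h$. The elements of $\{e,f\}\cup Y$ are eigenvectors of $\sigma$ in $L'$, and they are linearly independent modulo $p$ because $r\geq2$. Extend them to a basis of $L'$ consisting of eigenvectors. Give weight $0$ to $e$ and $f$, weight $1$ to the elements of $Y$, and weight $2$ to the others. This defines $M$.

\textit{Admissibility.} By the Vandermonde determinant, the vectors $(\ad h)^ne$ span $\bigoplus\Z_pe_i$ and the vectors $(\ad h)^nf$ span $\bigoplus\Z_pf_i$. The $e_i$ and $f_i$ generate the Lie algebra $L$, as $p\geq5$. So $M$ generates $L$, and $C\subset\cA_0$.

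\textit{The stabilizer.} Let $g\in C$ and write $\bar g$ for its reduction modulo $p$. By \eqref{eq:flag}, $\bar g$ preserves $W_0=\langle e,f\rangle$ and $W_1=\langle e,f,Y\rangle$. We have $g\sigma g^{-1}=\sigma^{\pm1}$. If the sign were negative, $\bar g$ would interchange $\bar L_1$ and $\bar L_{-1}$. This is impossible, since
\[ \dim(W_1\cap\bar L_1)=2\qquad\text{and}\qquad\dim(W_1\cap\bar L_{-1})=1. \]
Hence $g$ commutes with $\sigma$. Intersecting $W_0$ with $\bar L_{\pm1}$, we obtain $\bar ge=ae$ and $\bar gf=bf$ with $a,b\in\F_p^\times$.

It follows that $\bar gh=ab\,h$. So $\bar g$ preserves $\bigoplus\F_pe_i$ and $\bigoplus\F_pf_i$, and it conjugates $\ad h$ to $ab\cdot\ad h$. On the first of these spaces $\ad h$ has trace $r(r+1)/2\neq0$, which forces $ab=1$. Thus $\bar g$ commutes with $\ad h$ and preserves its eigenlines $\F_pe_i$ and $\F_pf_i$ in the two spaces. We conclude that $\bar ge_i=ae_i$ and $\bar gf_i=a^{-1}f_i$ for all $i$, that is, $\bar g=t(a)$.

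Finally we use the elements of weight $1$. For $\ell=3$, the vector $ae_1+a^{-2}e_{-\beta}$ lies in $W_1$, so $a^3=1$. For $\ell=4$, the vector $a^2e_\beta+a^{-2}e_{-\beta}$ lies in $W_1$, so $a^4=1$. In both cases $\bar g$ is the reduction of an element of $F$. Hence $C=PF$, and the last claim follows from Proposition \ref{prop:normalizer}.
\end{proof}

\subsection{The Lie algebra $\mathfrak{sl}_2$}\label{sec:sl2}

Choose $2\times2$ matrices $u,v$ over $\Z_p$ with $u^2=v^2=-1$ and $uv=-vu$. The basis $b_1=u/2$, $b_2=v/2$, $b_3=uv/2$ identifies $L=\mathfrak{sl}_2(\Z_p)$ with $\Z_p^3$ under the cross product. So $\cA=\mathrm{SO}_3(\Q_p)$.

Let $\mathsf S\cong\Sym(4)$ be the group of signed permutation matrices of determinant $1$. Let $\mathsf A\cong\Alt(4)$ be its derived subgroup and $\mathsf V\subset\mathsf A$ the diagonal subgroup, of order $4$. The group $\cA^+=\mathrm{PSL}_2(\Z_p)$ has index $2$ in $\cA_0$, so it contains $\mathsf A$. An element of $\cA$ that normalizes $\mathsf V$ permutes the coordinate axes. Therefore $N_\cA(\mathsf V)=N_\cA(\mathsf A)=\mathsf S$. This gives two admissible pairs, both with $L'=L$ and $P=1$.
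\begin{enumerate}[label=(\alph*)]
\item Take $F=\mathsf V$ and give $b_1,b_2,b_3$ the weights $0,1,2$. No non-trivial permutation of the axes respects the weights, so $C=\mathsf V$. By Proposition \ref{prop:normalizer}, $K_m$ is self-normalizing in $\cA$.
\item Take $F=\mathsf A$ and $M=L$. Then $C=\mathsf S$. We get $K_m=\cA_m\mathsf A$ and $N_\cA(K_m)=\cA_m\mathsf S$.
\end{enumerate}

Both groups contain involutions. To keep these out of the lattice, we link five copies of (b) by the simplex code of length $5$ over $\F_4=\F_2(\omega)$. Identify $\mathsf S$ with the group of maps $z\mapsto a\,\theta(z)+c$ of $\F_4$, where $a\neq0$ and $\theta$ is a field automorphism. The subgroup $\mathsf A$ corresponds to $\theta=1$. Put
\[ Z=\{(x,\ y,\ x+y,\ x+\omega y,\ x+\omega^2y)\mid x,y\in\F_4\}\subset\F_4^5. \]
Let $D\subset\mathsf A^5$ consist of the tuples of maps $(z\mapsto az+c_i)_{i=1}^5$ with $a\in\F_4^\times$ and $(c_i)\in Z$. It is a subgroup that projects onto each factor $\mathsf A$.

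\begin{lemma}\label{lem:code}
The group $D$ is self-normalizing in $\mathsf S^5$, and every involution of $D$ has a trivial coordinate.
\end{lemma}
\begin{proof}
An involution has $a=1$. The kernels of the five linear forms that define $Z$ are all five lines of $\F_4^2$. So one of the $c_i$ vanishes.

Let $g=(g_i)\in\mathsf S^5$ normalize $D$. By Sylow's theorem, we may multiply $g$ by an element of $D$ so that it normalizes the diagonal subgroup $\F_4^\times$. Then $g_i(z)=a_i\theta(z)$, with the same $\theta$ for all $i$, and $g$ preserves $Z$. The first three coordinates give $a_1=a_2=a_3$. The fourth gives $a_4=a_1$ and $\theta(\omega)=\omega$, so $\theta=1$. The fifth gives $a_5=a_1$. Hence $g\in D$.
\end{proof}

\subsection{Combining six primes}

Now let $\cL=\cL_1\oplus\dots\oplus\cL_d$ be semisimple with simple summands $\cL_j$, and let $p_1,\dots,p_6$ be distinct primes. We write
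\[ \cG=\prod_{i=1}^6\cA(p_i),\qquad\cG^+=\prod_{i=1}^6\cA^+(p_i),\qquad\cG_n=\prod_{i=1}^6\cA_n(p_i)\quad(n\geq0). \]

\begin{proposition}\label{prop:local}
There is a strictly decreasing sequence of open subgroups $K(1)\supsetneq K(2)\supsetneq\cdots$ of $\cG^+$ such that each $K=K(m)$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $N_\cG(K)=K$.
\item For every $j$, no element of $K$ of prime order acts non-trivially on all six Lie algebras $\cL_j\otimes\Q_{p_i}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For each $j$ we define a group $K^{(j)}\subset\prod_i\Aut(\cL_j\otimes\Z_{p_i})$ from the groups $K_{m+j}$.
\begin{itemize}
\item If $\cL_j$ has rank at least $2$, we use Lemma \ref{lem:higher} with $\ell=3$ at $p_1,\dots,p_5$ and with $\ell=4$ at $p_6$. We let $K^{(j)}$ be the product of these six groups.
\item If $\cL_j=\mathfrak{sl}_2(\Z)$, we use the pair (b) at $p_1,\dots,p_5$ and the pair (a) at $p_6$. The product of these six groups maps onto $\mathsf A^5$, and we let $K^{(j)}$ be the preimage of $D$.
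\end{itemize}
We identify isomorphic summands and use the same pairs $(F,M)$ for them. Put $K(m)=\prod_jK^{(j)}$. These groups are open, they lie in $\cG^+$ by (E3), and they decrease strictly by Lemma \ref{lem:recover}.

(i) Let $g=(g_i)\in\cG$ normalize $K$. Then $g_i$ normalizes the projection of $K$ to $\cA(p_i)$, which is the product over $j$ of the groups $K_{m+j}$. The automorphism $g_i$ permutes the simple ideals. If it sends the $j$-th ideal to the $j'$-th, then it conjugates $K_{m+j}$ to $K_{m+j'}$, so $j=j'$ by Proposition \ref{prop:normalizer}. We can thus treat each $j$ separately. In rank at least $2$, the $j$-th component of $g$ lies in $K^{(j)}$ by Lemma \ref{lem:higher}. For $\mathfrak{sl}_2$, its sixth coordinate lies in $K_{m+j}$ by (a). Its other coordinates lie in $\cA_{m+j}(p_i)\mathsf S$ by (b). Their image in $\mathsf S^5$ normalizes $D$, so it lies in $D$ by Lemma \ref{lem:code}.

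(ii) Suppose that an element of prime order $q$ acts non-trivially on all six Lie algebras. The groups $U_{m+j}P$ are torsion-free, so the element has an image of order $q$ in each of the six groups $F$. At $p_6$ the group $F$ has order $4$, so $q=2$. In rank at least $2$ this is absurd, as $F$ has order $3$ at $p_1$. For $\mathfrak{sl}_2$ we obtain an involution of $D$ with no trivial coordinate, contrary to Lemma \ref{lem:code}.
\end{proof}

\section{Asymmetric locally symmetric manifolds}\label{sec:asym}

We now intersect these groups with the maximal lattice $\Lambda$. Choose six primes to which both Lemma \ref{lem:approx} and Proposition \ref{prop:local} apply. Let $\rho=(\rho_{p_i})_i:\Delta\to\cG$ and put
\[ \Gamma_m=\Lambda\cap\rho^{-1}(K(m)). \]

\begin{proof}[Proof of Theorem \ref{thm:main}]
The given lattice lies in a maximal one, which we take as $\Lambda$. Write $K=K(m)$ and $\Gamma=\Gamma_m$. Since $\rho(\Lambda)\subset\cG_0$ and $K$ is open, $\Gamma$ has finite index in $\Lambda$. The closure of $\rho(\Lambda)$ contains $K$ by Lemma \ref{lem:approx}, so $\rho(\Gamma)$ is dense in $K$. In particular the groups $\Gamma_m$ decrease strictly.

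Suppose that $\gamma\in\Gamma$ has prime order. By Lemma \ref{lem:alpha}, $\alpha(\gamma)$ is a non-trivial automorphism of $\cL\otimes\E$. It preserves every simple ideal, because $\rho(\gamma)\in K$. So it acts non-trivially on some $\cL_j\otimes\E$, and hence on $\cL_j\otimes\Q_{p_i}$ for all $i$. This contradicts Proposition \ref{prop:local} (ii). Thus $\Gamma$ is torsion-free.

Let $g\in N_H(\Gamma)$, so that $g\in\Delta$. Then $\rho(g)$ normalizes the closure $K$ of $\rho(\Gamma)$, and Proposition \ref{prop:local} (i) gives $\rho(g)\in K$. It remains to show that $g\in\Lambda$. Choose $n$ with $\cG_n\subset K$ and put
\[ \Lambda'=\Lambda\cap\rho^{-1}(\cG_n)=\Gamma\cap\rho^{-1}(\cG_n). \]
Note that $\cG_n$ is normal in $\cG_0$. By the first expression, $\Lambda'$ is a normal subgroup of finite index in $\Lambda$. By the second, $g$ normalizes $\Lambda'$, since $\rho(g)\in\cG_0$. So $g\in\Lambda$ by \eqref{eq:max}, and therefore $g\in\Gamma$.
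\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (i), take $H=\Isom(X)$. The manifolds $\Gamma_m\backslash X$ have different volumes, and $H$ contains cocompact lattices by \cite{Bor63}. For (ii), let $H$ be the group of biholomorphisms.

For (iii), take $H=\Aut(\h)$, which is the isometry group of the Killing metric, and start from a cocompact lattice. Mostow rigidity \cite{Mos} gives $\Out(\Gamma_m)\cong N_H(\Gamma_m)/\Gamma_m=1$. By a theorem of Borel \cite{Bor83}, a finite group acting effectively on a closed aspherical manifold with centreless fundamental group embeds in the outer automorphism group of that group. This completes the proof.
\end{proof}

It matters that we started from a maximal lattice, as the next example shows.

\begin{example}[A manifold without asymmetric finite covers]\label{ex:covers}
Let $p$ be an odd prime. The principal congruence subgroup of level $p$ in $\SL_3(\Z)$ is torsion-free. We show that none of its finite index subgroups $\Gamma$ is self-normalizing in $\SL_3(\Z)$.

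Let $\overline\Gamma$ be the closure of $\Gamma$ in $\SL_3(\Z_p)\times\prod_{q\neq p}\SL_3(\Z_q)$. By the congruence subgroup property \cite{BMS}, $\Gamma=\SL_3(\Z)\cap\overline\Gamma$. Let $U$ be the projection of $\overline\Gamma$ to the first factor and let $U_0=\{u\mid(u,1)\in\overline\Gamma\}$. Then $U/U_0$ is a finite $p$-group. If it is non-trivial, let $z\in U$ represent a non-trivial central element. Otherwise, note that $U$ is a proper open subgroup of the pro-$p$ group of matrices that are upper unitriangular modulo $p$, and choose $z\notin U$ in this group normalizing $U$. In both cases $(z,1)$ normalizes $\overline\Gamma$ without belonging to it. The open coset $(z,1)\overline\Gamma$ meets the dense subgroup $\SL_3(\Z)$, and any element of the intersection lies in $N_{\SL_3(\Z)}(\Gamma)\setminus\Gamma$.
\end{example}

\section{Prescribing the isometry group}\label{sec:large}

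To prove Theorem \ref{thm:large} we pass to a subgroup of $\Gamma_m$ that cannot be distinguished from $\Gamma_m$ by congruences. We need two facts about finite groups. Recall that a \textit{section} of a group is a quotient of a subgroup.

\begin{lemma}\label{lem:jordan}
Fix $N$. If $n$ is large enough, then $\Alt(n)$ is not a section of $\GL_N(\Z/r\Z)$ for any $r\geq1$.
\end{lemma}
\begin{proof}
A non-abelian simple section of $\GL_N(\Z/r\Z)$ is a section of $\GL_N(\F_q)$ for some prime $q$. Choose $\ell\in\{2,3\}$ different from $q$. If $\Alt(n)$ is such a section, then an $\ell$-subgroup of $\GL_N(\F_q)$ maps onto $(\Z/\ell\Z)^{\lfloor n/4\rfloor}$. By Jordan's theorem, which holds for groups of order prime to the characteristic, this subgroup has an abelian subgroup of index bounded in terms of $N$. The latter is diagonalizable over $\overline{\F}_q$, so it is generated by $N$ elements. This bounds $n$.
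\end{proof}

Entin and Tsang \cite{ET} showed that every finite group is a normalizer quotient in all large symmetric and alternating groups. We need the following variant.

\begin{lemma}\label{lem:alternating}
Let $\Phi$ be a finite group and let $n$ be large enough. Let $Q$ be a finite group with a minimal normal subgroup $R\cong\Alt(n)^s$, where $s\geq1$. Then $Q$ has a subgroup $Q_1$ with $Q_1R=Q$ and $N_Q(Q_1)/Q_1\cong\Phi$.
\end{lemma}
\begin{proof}
By Frucht's theorem \cite{Fru}, $\Phi$ is the automorphism group of a finite simple graph $(V,E)$. Put $\Omega_v=\{v\}\times\{1,\dots,5\}$ for $v\in V$, and $\Omega_e=\{\{x,y\}\mid x\in\Omega_v,\ y\in\Omega_w\}$ for $e=\{v,w\}\in E$. Let $\Omega$ be the disjoint union of these sets and a set $\Omega_0$ with more than $25$ elements, chosen so that $|\Omega|=n$. The groups
\[ J=\Sym(\Omega_0)\times\prod_{v\in V}\Sym(\Omega_v)\qquad\text{and}\qquad J^+=J\rtimes\Phi \]
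act faithfully on $\Omega$, and $J$ contains an odd permutation. Put $T=J\cap\Alt(\Omega)$ and $T^+=J^+\cap\Alt(\Omega)$. Then $T^+/T\cong\Phi$, and $J$ acts trivially on this quotient by conjugation.

We claim that the normalizer of $T$ in $\Sym(\Omega)$ is $J^+$. An element $x$ of this normalizer also normalizes $[T,T]=\Alt(\Omega_0)\times\prod_v\Alt(\Omega_v)$. So it permutes the orbits of $[T,T]$, preserving their sizes. Thus it preserves $\Omega_0$ and induces permutations of $V$ and $E$. These form a graph automorphism, because the factor $\Alt(\Omega_v)$ acts non-trivially on $\Omega_e$ exactly when $v\in e$. After multiplying $x$ by an element of $J^+$, we may assume that it fixes $\Omega_0$ and all $\Omega_v$ pointwise. It then centralizes $[T,T]$ and preserves each $\Omega_e$. The points of $\Omega_e$ have pairwise distinct stabilizers in $[T,T]$, so $x=1$. This proves the claim.

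Conjugation gives a homomorphism $\psi:Q\to\Aut(R)=\Sym(\Omega)\wr\Sym(s)$. Put $Q_1=\psi^{-1}(J\wr\Sym(s))$. Since $J$ contains an odd permutation, $Q_1R=Q$. Moreover $Q_1\cap R=T^s$, and $Q_1$ permutes the factors of $R$ transitively. We have $N_Q(Q_1)=Q_1N_R(Q_1)$. An element of $N_R(Q_1)$ normalizes $T^s$, so it lies in $(T^+)^s$ by the claim. An element of $(T^+)^s$ normalizes $Q_1$ if and only if its class in $(T^+/T)^s\cong\Phi^s$ is fixed by $Q_1$. The group $Q_1$ acts on $\Phi^s$ just by permuting the coordinates. So $N_Q(Q_1)/Q_1\cong N_R(Q_1)/T^s$ is the diagonal copy of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Largeness and irreducibility are commensurability invariants, so we may assume that $\Lambda$ is maximal. Let $\Gamma=\Gamma_m$ and $K=K(m)$ be as in section \ref{sec:asym}. Fix $n\geq7$ so large that Lemma \ref{lem:alternating} applies, and that Lemma \ref{lem:jordan} applies both to $N$ from Lemma \ref{lem:linear} and to $\dim\g$. Call a finite group \textit{small} if $\Alt(n)$ is not one of its sections. Subgroups, quotients and extensions of small groups are small.

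Since $\Gamma$ is large, it has a normal subgroup of finite index that maps onto a non-abelian free group, and hence onto $\Alt(n)$. So $\Alt(n)$ is a composition factor of a finite quotient of $\Gamma$. Consequently $\Gamma$ has a finite quotient $Q$ with a minimal normal subgroup $R\cong\Alt(n)^s$. Let $\Theta\subset\Gamma$ be the preimage of the group $Q_1$ from Lemma \ref{lem:alternating}. Then $\Theta$ is torsion-free and $N_\Gamma(\Theta)/\Theta\cong\Phi$. It remains to prove that $N_H(\Theta)\subset\Gamma$.

First note that
\begin{equation}\label{eq:dense}
\Theta\,\Gamma'=\Gamma\quad\text{whenever $\Gamma'\lhd\Gamma$ and $\Gamma/\Gamma'$ is small.}
\end{equation}
Indeed, the image of $\Gamma'$ in $Q$ is normal with small quotient. It therefore meets $R$ non-trivially, and so it contains $R$. Now use $Q_1R=Q$.

Let $g\in N_H(\Theta)$. Then $g\in\Delta$ and
\[ g\Gamma g^{-1}=g\Lambda g^{-1}\cap\rho^{-1}\big(\rho(g)K\rho(g)^{-1}\big). \]
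By Lemma \ref{lem:linear}, the group $g\Lambda g^{-1}$ contains a normal subgroup of $\Lambda$ with small quotient. The open group $\rho(g)K\rho(g)^{-1}$ contains some $\cG_k$, and $\Lambda\cap\rho^{-1}(\cG_k)$ is also normal in $\Lambda$ with small quotient. Intersecting these two subgroups with $\Gamma$, we obtain $\Gamma'\lhd\Gamma$ with $\Gamma/\Gamma'$ small and $\Gamma'\subset g\Gamma g^{-1}$. We also have $\Theta=g\Theta g^{-1}\subset g\Gamma g^{-1}$. So \eqref{eq:dense} gives $\Gamma\subset g\Gamma g^{-1}$. The two lattices have the same covolume, hence they are equal. Theorem \ref{thm:main} now yields $g\in\Gamma$.

Finally, the covolume of $\Theta$ is at least that of $\Gamma_m$, which tends to infinity with $m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ago} I.~Agol, The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves and J.~Manning), \textit{Doc. Math.} 18 (2013).

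\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$, \textit{Publ. Math. IH\'ES} 33 (1967).

\bibitem{BL} M.~Belolipetsky and A.~Lubotzky, Finite groups and hyperbolic manifolds, \textit{Invent. Math.} 162 (2005).

\bibitem{Bor63} A.~Borel, Compact Clifford--Klein forms of symmetric spaces, \textit{Topology} 2 (1963).

\bibitem{Bor66} A.~Borel, Density and maximality of arithmetic subgroups, \textit{J. Reine Angew. Math.} 224 (1966).

\bibitem{Bor83} A.~Borel, On periodic maps of certain $K(\pi,1)$, in \textit{Collected Papers III}, Springer, 1983.

\bibitem{CS} D.~Cartwright and T.~Steger, Enumeration of the 50 fake projective planes, \textit{C. R. Math. Acad. Sci. Paris} 348 (2010).

\bibitem{CLR} D.~Cooper, D.~D.~Long and A.~W.~Reid, Essential closed surfaces in bounded 3-manifolds, \textit{J. Amer. Math. Soc.} 10 (1997).

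\bibitem{ET} A.~Entin and C.~Tsang, Normalizer quotients of symmetric groups and inner holomorphs, \textit{J. Pure Appl. Algebra} 229 (2025).

\bibitem{Fru} R.~Frucht, Herstellung von Graphen mit vorgegebener abstrakter Gruppe, \textit{Compositio Math.} 6 (1939).

\bibitem{GR} H.~Garland and M.~S.~Raghunathan, Fundamental domains for lattices in ($\mathbb R$-)rank 1 semisimple Lie groups, \textit{Ann. of Math.} 92 (1970).

\bibitem{Gre} L.~Greenberg, Maximal groups and signatures, in \textit{Discontinuous Groups and Riemann Surfaces}, Ann. of Math. Studies 79, 1974.

\bibitem{Koj} S.~Kojima, Isometry transformations of hyperbolic 3-manifolds, \textit{Topology Appl.} 29 (1988).

\bibitem{KS} A.~Kolpakov and L.~Slavich, Symmetries of hyperbolic 4-manifolds, \textit{Int. Math. Res. Not.} (2016).

\bibitem{LW} M.~Lathouwers and T.~Witdouck, $R_\infty$--property for groups commensurable to nilpotent quotients of RAAGs, arXiv preprint, 2024.

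\bibitem{LR} D.~D.~Long and A.~W.~Reid, On asymmetric hyperbolic manifolds, \textit{Math. Proc. Cambridge Philos. Soc.} 138 (2005).

\bibitem{Lub} A.~Lubotzky, Free quotients and the first Betti number of some hyperbolic manifolds, \textit{Transform. Groups} 1 (1996).

\bibitem{MR} C.~Maclachlan and A.~W.~Reid, \textit{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.

\bibitem{Mar} G.~A.~Margulis, \textit{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{Mos} G.~D.~Mostow, \textit{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies 78, 1973.

\bibitem{Nor} M.~V.~Nori, On subgroups of $\GL_n(\F_p)$, \textit{Invent. Math.} 88 (1987).

\bibitem{Pup} V.~Puppe, Do manifolds have little symmetry?, \textit{J. Fixed Point Theory Appl.} 2 (2007).

\bibitem{Rag} M.~S.~Raghunathan, \textit{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Wei} B.~Weisfeiler, Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups, \textit{Ann. of Math.} 120 (1984).

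\end{thebibliography}
\end{document}
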